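\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\key}{\mathrm{key}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\ds}{\mathcal{D}}
\newcommand{\inner}{\mathcal{A}}
\newcommand{\Visit}{\textsc{Visit}}
\newcommand{\Close}{\textsc{Close}}
\newcommand{\FindGroups}{\textsc{FindGroups}}
\newcommand{\Advance}{\textsc{Advance}}
\DontPrintSemicolon

\title{A Faster Algorithm for Knuth's Generalized Shortest Path Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

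\begin{abstract}
Knuth's generalization of the shortest path problem covers shortest hyperpaths, lightest derivations and two-player shortest path games. We solve it deterministically in $O(m\sqrt{\log n}\,(\log\log n)^{1/4+o(1)})$ time for instances with $n$ variables and total size $m$, where the cost functions are black boxes of any arity. On sparse instances this breaks the sorting barrier of the previous bound $O(m+n\log n)$ [Knuth 1977; Fredman, Tarjan 1987]. The same framework solves the discretized eikonal equation on an $n$-point grid exactly in $O(n)$ time, for every speed function.
\end{abstract}

\section{Introduction}

In 1977 Knuth~\cite{Knu77} observed that Dijkstra's method~\cite{Dij59} applies well beyond paths. An instance of his \emph{grammar problem} has $n$ variables and a list of rules $v\gets g(u_1,\dots,u_a)$ of total size $m$. Each $g$ is \emph{superior}: it is nondecreasing in every argument and never smaller than any of them. The task is to find the least value that the rules can derive for each variable. Rules $v\gets u+w_{uv}$ give single-source shortest paths (SSSP). Rules with several arguments give shortest hyperpaths~\cite{GLPN93}, best parses in weighted deduction~\cite{Ned03}, values of shortest path games~\cite{KBB08}, and the arrival times computed by the fast marching method~\cite{Tsi95,Set96}.

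Knuth's algorithm fixes the variables in increasing order of value. With a Fibonacci heap it takes $O(m+n\log n)$ time~\cite{FT87}, and no comparison-based implementation can do better, since it sorts the values. For ordinary directed graphs this barrier has fallen. Duan, Mao, Mao, Shu and Yin~\cite{DMMSY25} solved SSSP in $O(m\log^{2/3}n)$ time, and Duan, Mao, Shu and Yin~\cite{DMSY26} reached $O(m\sqrt{\log n}+\sqrt{mn\log n\log\log n})$. Both analyses rely on each vertex inheriting its distance from a single predecessor. To our knowledge, the bound for the grammar problem has not improved since 1987, even when every rule is a sum or a maximum.

We show that sorting can be avoided in the full generality of Knuth's problem. Logarithms are to base two. Put $\lambda(x)=1$ for $x\le2$ and $\lambda(x)=\sqrt{\log x\cdot\lambda(\log x)}$ for $x>2$, so that
\[
\lambda(n)=\sqrt{\log n\,\sqrt{\log\log n\,\sqrt{\log\log\log n\cdots}}}\;=\;\sqrt{\log n}\,(\log\log n)^{1/4+o(1)} .
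\]

\begin{theorem}\label{thm:main}
The grammar problem with arbitrary superior functions can be solved deterministically in $O(m\,\lambda(n))$ time.
\end{theorem}

This improves on $O(m+n\log n)$ whenever $m=o(n\log n/\lambda(n))$. The bound therefore holds for hyperpaths, for games, and for fast marching schemes on arbitrary meshes with bounded stencils (Section~\ref{sec:apps}). On grids, our framework can be combined with a technique of Henzinger, Klein, Rao and Subramanian~\cite{HKRS97} to reach optimal time.

\begin{theorem}\label{thm:grid}
In every fixed dimension, the first-order upwind discretization of the eikonal equation on a cubic grid of $n$ points can be solved exactly in $O(n)$ time, with a constant independent of the speed function and the boundary data.
\end{theorem}

\subsection{Technical Overview}

The algorithms of \cite{DMMSY25,DMSY26} divide the range of distances recursively, with branching about $2^t$ and depth about $(\log n)/t$. Directing a frontier vertex to its sub-call costs $O(t)$, so doing this for every vertex on every level would amount to sorting. The key idea of \cite{DMSY26} is to run a small search from each frontier vertex and to cut the resulting forest into connected pieces of size $\Theta(k)$. Each piece is represented by one \emph{pivot}. A piece needs a new pivot only when it is spread over several sub-calls. In that case one of its edges has its ends in different sub-calls, which happens to each edge once in the whole recursion. This grouping and charging scheme is also the engine of our algorithm.

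A rule such as $v\gets u_1+u_2$ breaks the surrounding argument. No single path certifies the value of $v$. A search from a correctly labeled vertex need not produce correct labels, because the other argument may still be wrong. Moreover, a rule of large arity is too expensive to evaluate each time an argument changes.

We respond by removing correct values from the analysis altogether. We study a \emph{relaxation process}, in which scanning a pending node may lower the keys of its out-neighbors and make them pending. The new keys may be chosen by an adversary, provided that they exceed the key of the scanned node. A \emph{scheduler} picks the order of scans and must leave nothing pending. The grammar problem reduces to such a process on $O(m)$ nodes. In the reduction, a delay path in front of each rule pays for its evaluations.

The main difficulty is that speculative scans create new pending nodes on every level, and we cannot afford a search from each of them. We keep these nodes in a heap-ordered forest, below the node whose search produced them. Only the roots, represented by \emph{tokens}, take part in the recursion. New roots arise when a search runs out of work, and we show that only $O(1)$ of them per node are ever handed to another call.

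Finally, a local search is itself a relaxation process, and our bookkeeping costs $O(1)$ per node per level. So a scheduler that spends $c$ per node on logarithmic sizes yields one that spends $O(\sqrt{c\log n})$ per node on size $n$. Iterating this step produces $\lambda(n)$.

\subsection{Related Works}

Ramalingam and Reps~\cite{RR96} gave an incremental algorithm for a version of the grammar problem, and Sanada et al.~\cite{SMPH26} recently studied the scope of Dijkstra's method in a coalgebraic setting. The tree partition in \cite{DMSY26} originates in work on bottleneck paths~\cite{DLWX18}.

For SSSP with $m=O(n)$, Grishin and Zabokritskiy~\cite{GZ26} obtain $O(n\sqrt{\log n}(\log\log n)^{1/4})$ time. On ordinary graphs this is slightly faster than Theorem~\ref{thm:main}, but it ranks short walks by length in advance, which is not possible for black-box rules. They run the recursion of \cite{DMSY26} inside its own local searches, an idea they credit to a public draft named B1. Kadria and Roditty~\cite{KR26} use a similar nesting for undirected graphs. We borrow this idea and repeat it to unbounded depth. We do not claim that $\lambda(n)$ is optimal.

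Fast marching~\cite{Tsi95,Set96} takes $O(n\log n)$ time. The linear-time variant of \cite{YBS06} is approximate, and at a fixed accuracy its cost grows with the ratio of the extreme speeds~\cite{RS07}. Chacon and Vladimirsky~\cite{CV12} proposed two-scale hybrids of marching and sweeping. We know of no earlier exact linear bound that is uniform in the speed function.

\section{Preliminaries}

Values lie in a totally ordered set $\mathbb{D}$ with a largest element $\infty$. A rule $r$ has a \emph{head} variable, a list of $a_r\ge0$ argument variables, and a superior function $g_r:\mathbb{D}^{a_r}\to\mathbb{D}$. Rules of arity $0$ are constants. A \emph{derivation} of $v$ consists of a rule $r$ with head $v$ and a derivation of each argument. Its cost is $g_r$ applied to their costs. Let $\val(v)$ be the least cost of a derivation of $v$, or $\infty$ if there is none. The size of the instance is $m=n+\sum_r(a_r+1)$. We compute all values, together with one rule for each variable of finite value, such that these rules unfold into optimal derivations.

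\subsection{Computational Model}

Values can only be copied, compared, and passed to the functions $g_r$. A comparison takes $O(1)$ time and an evaluation of $g_r$ takes $O(a_r+1)$ time. Pointers and counters have $O(\log m)$ bits and are handled in constant time. For hyperpaths and games this is the comparison-addition model.

\subsection{Relaxation Processes}\label{sec:process}

A \emph{relaxation process} lives on a fixed directed graph $\Gamma$ with out-degree at most two and arbitrary in-degree. Each node $v$ has a key $\key(v)$ from a totally ordered set, and is \emph{pending} or \emph{idle}. Initially some nodes are pending, with distinct finite keys, and the others are idle with key $\infty$.

A pending node $v$ may be \emph{scanned}. This makes $v$ idle and \emph{touches} some of its out-neighbors. A touched node $u$ becomes pending and receives a key $\kappa$, never used before, with
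\begin{equation}\label{eq:touch}
\key(v)<\kappa<\text{the old key of }u .
\end{equation}
Apart from this, the touched nodes and their keys are arbitrary. A node is \emph{reached} once it has been pending.

A \emph{scheduler} is a deterministic algorithm that is given the initially pending nodes, learns the touched nodes after each scan, and may store and compare keys. It must stop with no node pending. It has \emph{rate $c$ for size $N$} if it takes time at most $c\nu$ in every execution that reaches $\nu\le N$ nodes, where a scan counts as one step.

\begin{observation}\label{ob:rate}
(a) There is a scheduler of rate $O(\log N)$ for size $N\ge2$.
(b) If a scheduler of rate $c$ for size $N$ is interrupted when $\nu\le N$ nodes have been reached, it has used time at most $c\nu$.
\end{observation}
\begin{proof}
For (a), always scan the pending node of smallest key, using a binary heap. The scanned keys increase, so by \eqref{eq:touch} no scanned node is touched again. For (b), the process could continue by never touching another node.
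\end{proof}

\subsection{Degree Reduction and Tie-Breaking}\label{sec:reduction}

We turn a grammar into a process. The nodes of $\Gamma$ are the variables and the following \emph{helpers}.
\begin{itemize}
\item If a variable $v$ occurs $j$ times as an argument, add a path $v\to y_1\to\dots\to y_j$ of \emph{copies}, one for each occurrence.
\item For a rule of arity $a\ge1$ with head $v$, add a path $z_1\to\dots\to z_{2a}\to v$. For $1\le i\le a$, add an edge to $z_i$ from the copy assigned to the $i$th argument.
\end{itemize}
There are at most $3m$ nodes. Every out-degree is at most two, and every helper has one or two in-neighbors.

A finite key is a triple $(x,j,-\sigma)$, ordered lexicographically. Here $x<\infty$ is a value, $j$ is an integer, and $\sigma$ is a counter that is incremented whenever a key is assigned. We call $(x,j)$ the \emph{label} of the node $w$ and write $d[w]=x$; unreached nodes have $d[w]=\infty$. Initially, each variable with a finite constant rule is pending with label $(x,0)$, where $x$ is its least constant, and that rule is recorded. A scan of $w$ treats each out-neighbor $u$ as follows.
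\begin{itemize}
\item Suppose $u$ is a helper. If all its in-neighbors have finite keys, let $(x,j)$ be the largest of their labels, and touch $u$ with label $(x,j+1)$.
\item Suppose $u$ is a variable, so that $w$ is the last helper of a rule $u\gets g(u_1,\dots,u_a)$. Let $(x,j)$ be the label of $w$ and put $y=\max\{x,\,g(d[u_1],\dots,d[u_a])\}$. If $y<d[u]$, touch $u$ with label $(y,j+1)$ and record the rule at $u$.
\end{itemize}

\begin{lemma}[Reduction]\label{lem:reduction}
This is a relaxation process, and any $q$ scans can be carried out in $O(m+q)$ total time. When no node is pending, $d[v]=\val(v)$ for every variable $v$, and the recorded rules unfold into optimal derivations.
\end{lemma}

The proof is in Appendix~\ref{app:reduction}.

\subsection{The Open Forest and Tokens}\label{sec:forest}

Our scheduler maintains a rooted forest of \emph{open} nodes with two invariants.
\begin{enumerate}
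\item[(F1)] Every pending node is open.
\item[(F2)] If $u$ is a child of $v$, then $(v,u)$ is an edge of $\Gamma$ and $\key(v)<\key(u)$.
\end{enumerate}
At the start, each pending node forms its own tree. The forest changes through two operations.
\begin{description}
\item[\Visit$(v)$,] for an open node $v$. If $v$ is idle, do nothing. Otherwise scan $v$ and make each touched node a child of $v$. A touched node that was already open leaves its old position and keeps its children.
\item[\Close$(K)$,] for a set $K$ of idle nodes that forms a subtree containing a root. Remove $K$ from the forest. The remaining children of its nodes become roots.
\end{description}
Both operations preserve the invariants, by \eqref{eq:touch}. The structure stays acyclic by (F2).

Whenever a node $x$ becomes a root, including at the start, we create a \emph{token} $(x,\key(x))$. The token is \emph{live} until $x$ is touched or closed, and is \emph{dead} from then on. Liveness can be tested in constant time. A former root must be touched before it can be a root again, so different tokens have different keys. A token created by \Close{} has a \emph{witness}, the edge $(v,x)$ from the former parent of $x$.

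Let $\mu$ be the smallest key of an open node, or $\infty$ if no node is open. By (F2), $\mu$ is also the smallest key of a live token.

\begin{observation}\label{ob:mu}
The quantity $\mu$ never decreases. A node with key below $\mu$ is never open again, and its key is final. If a node is open at some moment, all its later keys are at least the value of $\mu$ at that moment.
\end{observation}
\begin{proof}
By \eqref{eq:touch}, each new key exceeds the key of an open node, and hence exceeds $\mu$. It is also smaller than the key that it replaces.
\end{proof}

\section{The Main Result}

\begin{lemma}[Nesting]\label{lem:main}
There is an absolute constant $C$ with the following property. Let $N\ge256$ and $c\ge2$. From a scheduler $\inner$ of rate $c$ for size $\lfloor\log N\rfloor$ we can construct a scheduler of rate $C\sqrt{c\log N}$ for size $N$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
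Enlarge $C$ so that $C\ge2$ and Observation~\ref{ob:rate}(a) gives rate $C^2$ for all $N<256$. The function $\lambda$ is nondecreasing. By induction on $N$, there is a scheduler of rate $C^2\lambda(N)$ for size $N$, because
\[
C\sqrt{C^2\lambda(\log N)\log N}=C^2\lambda(N).
\]
It consists of $O(\log^*N)$ nested schedulers. Their parameters are computed once, and each has $O(1)$ fields per node, allocated once. A finished or interrupted run resets the fields it has written, which costs a constant factor that we include in $C$.

With $N=3m$, Lemma~\ref{lem:reduction} gives time $O(m\lambda(3m))$. If $m<n\log n$, this is $O(m\lambda(n))$. Otherwise the algorithm of \cite{Knu77,FT87} already takes $O(m)$ time.
\end{proof}

The rest of this section proves Lemma~\ref{lem:main}. If $c>\log N$, Observation~\ref{ob:rate}(a) suffices, so assume $2\le c\le\log N$. Set
\[
t=\bigl\lceil\sqrt{c\log N}\,\bigr\rceil,\qquad k=\lfloor t/c\rfloor+1,\qquad L=\lceil(\log N)/t\rceil .
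\]
These parameters satisfy
\begin{equation}\label{eq:par}
2\le k\le t,\quad t<kc\le2t,\quad k+1\le\lfloor\log N\rfloor,\quad L\le t,\quad c(L+1)\le3t .
\end{equation}
The recursion has levels $0,\dots,L$. A call on level $l$ has input limit $s_l$, batch size $M_l$ and budget $R_l$, where
\[
s_l=2t\,2^{lt},\qquad M_l=2^{(l-1)t},\qquad R_l=16t^3\,2^{lt}.
\]
The batch size is used only for $l\ge1$.

\subsection{Finding Groups}

Fix a bound $B$ and a root $x$ with $\key(x)<B$. The \emph{local process from $x$} has a set $K$ of reached nodes. Initially $K=\{x\}$, and $x$ is locally pending with key $\key(x)$. A local scan of $v$ performs \Visit$(v)$. It then locally touches each child $u$ of $v$ that has $\key(u)<B$ and either lies outside $K$ or was touched in this visit. Such a node receives the local key $\key(u)$ and joins $K$. The edge $(v,u)$ through which $u$ first joins $K$ is its \emph{discovery edge}. Note that the local process also passes through open nodes that are already idle.

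\begin{lemma}[Local Process]\label{lem:local}
The local process is a relaxation process, and a local scan takes $O(1)$ time. If no node is locally pending, then \Close$(K)$ is permitted. It creates at most $|K|+1$ tokens, all with key at least $B$.
\end{lemma}
\begin{proof}
Keys in $K$ are below $B$ and can only fall. So every actual touch of a node of $K$ is also a local touch, and local keys equal actual keys on $K$. A locally touched node either had local key $\infty$ or has just had its key lowered. Its new local key has not been used locally before, and by (F2) it exceeds $\key(v)$. Thus \eqref{eq:touch} holds.

All keys in $K$ are at least $\key(x)$, so $x$ is never touched and remains a root. Every other node of $K$ is a child of the node that last touched it locally. Hence $K$ is a subtree containing $x$.

Suppose nothing is locally pending. Each node of $K$ was visited after its last touch, so it is idle. Let $u$ be a child of $v\in K$. A node gains children only when it is visited, and any touch of $u$ moves $u$ under the node being visited. So $u$ was a child of $v$, with its present key, right after the last visit of $v$. Therefore $u\in K$ or $\key(u)\ge B$. Finally, the nodes of $K$ have at most $2|K|$ children, of which $|K|-1$ lie in $K$.
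\end{proof}

Algorithm~\ref{alg:groups} runs $\inner$ on such processes and collects discovery edges in an auxiliary forest $F$. This forest is separate from the open forest, and we ignore the directions of its edges. As in \cite{DMSY26}, a search ends when it becomes large, meets an earlier tree, or runs out of work. In the last case we say that it \emph{fails}.

\begin{algorithm}[ht]
\caption{\FindGroups$(B,S)$}\label{alg:groups}
\KwIn{A bound $B$ and the set $S$ of all live tokens with key below $B$}
$F\gets$ the empty forest;\quad $W\gets\emptyset$\;
\ForEach{token $(x,\kappa)\in S$ that is live at its turn and has $x\notin F$}{
  Run $\inner$ on the local process from $x$, and interrupt it as soon as a local scan leaves $K\cap F\ne\emptyset$ or $|K|\ge k$\;
  \uIf{$K\cap F\neq\emptyset$}{
    Add to $F$ the nodes of $K\setminus F$, their discovery edges, and the discovery edge of one node of $K\cap F$\;
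  }\uElseIf{$|K|\ge k$}{
    Add $K$ and its discovery edges to $F$ as a new tree\;
  }\Else{
    \Close$(K)$, and add the new tokens to $W$\;
  }
}
Cut a preorder list of each tree of $F$ into \emph{segments} of $k$ to $2k-1$ consecutive nodes\;
For each segment, form a \emph{group} from the live tokens of $S$ on its nodes\;
\Return the nonempty groups, and $W$\;
\end{algorithm}

\begin{lemma}[Finding Groups]\label{lem:groups}
Algorithm~\ref{alg:groups} takes $O(1+|S|+c|F|+tq)$ time, where $q$ is the number of failed searches. Moreover:
\begin{enumerate}
\item Every token of $S$ that is still live lies in exactly one group. Each failed search kills the token from which it started.
\item The list $W$ has at most $k|S|$ tokens, all with key at least $B$.
\item We have $|F|\le(k+1)|S|$, and every node of $F$ was open with key below $B$ at some moment of the procedure.
\item For any coloring of the nodes of $F$ with $b$ bichromatic edges, the number of colors in a segment, summed over all segments, is at most $|F|/k+2b$.
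\end{enumerate}
\end{lemma}
\begin{proof}
A local scan adds at most two nodes, so $|K|\le k+1$. By \eqref{eq:par} and Observation~\ref{ob:rate}(b), a search takes $O(c|K|)$ time. This is $O(t)$ for a failed search. In a search that meets $F$, the at most two nodes of $K\cap F$ were added by the last scan, so they are leaves of the tree of discovery edges. Hence $F$ remains a forest whose trees have at least $k$ nodes, and $|K|\le3|K\setminus F|$. The searches that do not fail thus cost $O(c|F|)$ in total.

A token that survives was live at its turn and did not start a failed search, so its node is in $F$. This gives item~1. Item~2 follows from Lemma~\ref{lem:local}, and item~3 is immediate. For item~4, there are at most $|F|/k$ segments. The tree paths between consecutive nodes of a preorder use each edge at most twice, so the color changes at most $2b$ times along the lists.
\end{proof}

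\subsection{Data Structure}

In place of the block structure of \cite{DMSY26} we use selectable heaps, which have constant insertion time.

\begin{lemma}[Sandlund and Zhang~\cite{SZ22}]\label{lem:heap}
There is a deterministic comparison-based heap that supports creation, insertion and finding the minimum in $O(1)$ amortized time. If it holds $h$ entries, the $j$ smallest can be removed and returned, in no particular order, in $O(j\max\{1,\log(h/j)\})$ amortized time.
\end{lemma}

The structure is an ordinary Fibonacci heap, so its contents can be listed in $O(h)$ time. Each of our entries is a \emph{single} token or a group. A group is keyed by its \emph{pivot}, the token that had the smallest key when the group was last inserted. We do not update an entry when one of its tokens dies.

\subsection{The Recursive Procedure}

The procedure \Advance$(B,S,l)$, shown in Algorithm~\ref{alg:advance}, tries to raise $\mu$ to at least $B$. The scheduler calls it once, with $B=\infty$, the initial tokens as $S$, and $l=L$.

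A call on level $l\ge1$ \emph{releases} those tokens of its list $W$ that are still live when it ends. A call on level $0$ follows Dijkstra's order and releases each token that it creates at once (Section~\ref{sec:base}). Every call stops early if the releases counted by its loop exhaust its budget. A call is \emph{full} if its heap $\ds$ is empty at the end, and \emph{partial} otherwise.

\begin{algorithm}[ht]
\caption{\Advance$(B,S,l)$}\label{alg:advance}
\KwIn{A bound $B$, the set $S$ of all live tokens with key below $B$, and a level $l$ with $|S|\le s_l$}
\KwOut{A list of live tokens, and the number of tokens released during the call}
\lIf{$l=0$}{\Return the result of Algorithm~\ref{alg:base}}
Run \FindGroups$(B,S)$, keep its list $W$, and insert its groups into a new heap $\ds$\;
$Z\gets\emptyset$;\quad $\rho\gets0$\;
\While{$\ds$ is nonempty and $\rho<R_l$}{
  Remove the $\min\{M_l,|\ds|\}$ smallest entries from $\ds$\;
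  $B'\gets$ the smallest key left in $\ds$, or $B$ if $\ds$ is empty\;
  $S'\gets$ the live tokens among the removed singles\;
  \ForEach{removed group $P$}{
    Delete the dead tokens of $P$, and move those with key below $B'$ to $S'$\;
    \lIf{$P\ne\emptyset$}{choose a new pivot and reinsert $P$ into $\ds$}
  }
  $(Z',\rho')\gets$ \Advance$(B',S',l-1)$;\quad $\rho\gets\rho+\rho'$\;
  \ForEach{token $\tau\in Z'$}{
    \leIf{the key of $\tau$ is below $B$}{insert $\tau$ into $\ds$ as a single}{add $\tau$ to $Z$}
  }
}
Delete the dead tokens of $W$ and release the others\;
\Return the live tokens in $\ds$, $Z$ and $W$, and the number $\rho+|W|$\;
\end{algorithm}

\subsection{Observations and Discussions on the Algorithm}

We use a subscript $X$ for the objects of a call $X$, and refer to one iteration of its loop as a \emph{round}. While $X$ runs, $\mu$ sweeps an interval of keys. The nodes whose final keys lie in this interval pay for the call. The algorithm never has to identify them.

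Three facts explain the running time. First, speculation is harmless. Keys only fall, so a node seen below $B_X$ stays below $B_X$, and it is among the paying nodes if $X$ is full. Second, one edge may witness many tokens, but each of them dies before the next is created. After a full call the tail of the edge is finished, so only the last token matters. Third, a partial call releases far more tokens than it received. It therefore has enough paying nodes to cover any wasted work.

As a result, each node pays $O(c)$ on each level, and each edge pays $O(t)$ a constant number of times. The total is $O(cL+t)=O(t)$ per node. The next two subsections prove these statements.

\subsection{Correctness Analysis}

\begin{lemma}[Tokens]\label{lem:correct}
A call that meets the input condition of Algorithm~\ref{alg:advance} terminates, and its recursive calls also meet that condition. Moreover:
\begin{enumerate}
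\item It returns exactly the tokens that are live at its end and either lie in $S$ or were created during the call. The latter have been released by the call or a descendant.
\item The call and its descendants release at most $2R_l$ tokens, and $|\ds|\le s_l+2R_l$ throughout.
\item If the call is full, then $\mu\ge B$ at its end.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $l$; the case $l=0$ is in Section~\ref{sec:base}. The following invariant holds between rounds. Each live token that lies in $S$ or was created during the call is stored once: in $\ds$ if its key is below $B$, and in $Z$ or $W$ otherwise. All other live tokens have key at least $B$ by the input condition. Lemma~\ref{lem:groups} establishes the invariant.

Consider a round. The keys of the entries are distinct, and the key of a group is a lower bound for its tokens. Hence the removed entries have keys below $B'$, and the entries left behind contain no token with key below $B'$. So $S'$ is the set of all live tokens with key below $B'$. Also $|S'|\le2kM_l\le s_{l-1}$. Item~1 for the child restores the invariant. At the end of the call, the invariant gives items~1 and~3.

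Before each round $\rho<R_l$. So the total number of releases is at most $R_l+2R_{l-1}+ks_l\le2R_l$, using $t\ge2$. Each token that enters $\ds$ lies in $S$ or was released by a descendant. This gives item~2, and shows that only finitely many tokens ever enter $\ds$.

A round with a partial child increases $\rho$. In a round with a full child, the token that supplied the key of a removed entry leaves $\ds$ and is dead when the child ends. Both kinds of round can therefore occur only finitely often.
\end{proof}

The top call meets the input condition, since $N\le s_L$. Let $\nu\le N$ be the number of nodes reached, and call the key of a node at the end of the top call its \emph{final key}. For a call $X$, let $\mu^-_X$ and $\mu^+_X$ be the values of $\mu$ at its start and end. Define
\[
U_X=\{v:\ \text{the final key of $v$ lies in }[\mu_X^-,\mu_X^+)\}.
\]

\begin{observation}\label{ob:window}
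(a) The sets $U_X$ on one level are disjoint, and $U_Y\subseteq U_X$ if $Y$ is a child of $X$.
(b) If $X$ is full, then $U_X$ contains every node that is open with key below $B_X$ at some moment of $X$.
\end{observation}
\begin{proof}
Part (a) holds because $\mu$ never decreases. In (b), the final key is at least $\mu_X^-$ by Observation~\ref{ob:mu}, and it is below $B_X\le\mu_X^+$.
\end{proof}

A token is \emph{firm} if it is released by a full call or by a call on level $0$.

\begin{lemma}[Firm Tokens]\label{lem:firm}
If $X$ releases a firm token with witness $(v,u)$, then $v\in U_X$. Each edge is the witness of at most one firm token.
\end{lemma}
\begin{proof}
Suppose $X$ is a full call on a positive level. It closed $v$ with key below $B_X$, so $v\in U_X$. The release takes place at the end of $X$, when $\key(v)<B_X\le\mu$. If $X$ is on level $0$, then $\key(v)=\mu$ just before $v$ is closed and $\key(v)<\mu$ just after (Section~\ref{sec:base}). Again $v\in U_X$, and $\key(v)<\mu$ at the release. In both cases $v$ is never open after the release, so no token with witness $(v,u)$ is created after it.

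Now let $\tau_1,\tau_2$ be firm tokens with witness $(v,u)$, where $\tau_1$ was created first. By the above, $\tau_2$ was created before $\tau_1$ was released. Just before the creation of $\tau_2$, the node $u$ was not a root, so $\tau_1$ was dead. But only live tokens are released.
\end{proof}

\begin{lemma}[Size Constraints]\label{lem:size}
A partial call $X$ on level $l$ satisfies $|U_X|\ge4t^32^{lt}$. In particular, $|U_X|\ge2t^2|S_X|$ and $|U_X|\ge tM_{l+1}$. The top call is full, so it leaves no node pending.
\end{lemma}
\begin{proof}
We use induction on $l$. The loop of $X$ counted at least $R_l$ releases. They were made by proper descendants of $X$, or by $X$ itself if $l=0$. By Lemma~\ref{lem:firm} and the out-degree bound, at most $2|U_X|$ of these tokens are firm.

The others come from partial descendants $Y$ on levels $1,\dots,l-1$. By Lemma~\ref{lem:groups} and induction, such a call releases at most $k|S_Y|\le|U_Y|/(2t)$ tokens. Observation~\ref{ob:window}(a) and $l\le t$ bound their total by $|U_X|/2$. Hence $16t^32^{lt}=R_l\le\frac52|U_X|$, which proves the bound.

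A partial top call would have $|U_X|>2^{Lt}\ge N$, which is impossible. So $\mu=\infty$ at the end, and by (F1) nothing is pending.
\end{proof}

\subsection{Time Analysis}

\begin{lemma}[Running Time]\label{lem:time}
The top call takes $O(t\nu)$ time.
\end{lemma}
\begin{proof}
Observation~\ref{ob:window}(a) and Lemma~\ref{lem:size} give
\begin{equation}\label{eq:sums}
\sum_X|U_X|\le(L+1)\nu,\qquad \sum_{X\text{ partial}}|S_X|\le\frac{(L+1)\nu}{2t^2}\le\frac{\nu}{t}.
\end{equation}
Every call has $|S_X|\le|U_X|$, and every call on a positive level has $|F_X|\le|U_X|$. For full calls this follows from Observation~\ref{ob:window}(b). For partial calls it follows from Lemma~\ref{lem:size} and $|F_X|\le(k+1)|S_X|$.

There are at most $\nu$ initial tokens and $2\nu$ firm tokens. By \eqref{eq:sums}, at most $k\nu/t\le\nu$ further tokens are released. So at most $4\nu$ tokens are initial or released, and only these can appear in an input or a heap. We now bound each type of work. The constant overhead of a recursive call is charged to an entry removed in its round.

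\paragraph{Searches.} Each failed search kills an input token, so there are at most $4\nu$ of them. By Lemma~\ref{lem:groups}, \eqref{eq:par} and \eqref{eq:sums}, all runs of \FindGroups{} take $O(c(L+1)\nu+t\nu)=O(t\nu)$ time. This also covers the first insertion of each group and the filtering of $W$.

\paragraph{Base cases.} A call on level $0$ costs $O(t)$ per input token and per released token. The total is $O(t\nu)$.

\paragraph{Returned tokens.} A call spends $O(1)$ time on each token returned by a child, and $O(|S_X|)$ further time to assemble its own result. A token returned by $X$ lies in $S_X$ or was released by $X$ or a descendant. For a given token, the second case applies to at most $L+1$ calls. The total is $O((L+1)\nu)=O(t\nu)$.

\paragraph{Removals from the heaps.} On level $l\ge1$ we have $|\ds|/M_l=2^{O(t)}$. By Lemma~\ref{lem:heap}, each removed entry costs $O(t)$, including the $O(k)$ time to process a group. It remains to show that $O(\nu)$ entries are removed in total. We distinguish four cases.
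\begin{enumerate}
\item \emph{Singles.} A removed single is discarded or passed to a child. Before it can be a single again, it must be returned by a call that had it as input. That call is partial, since a full call leaves no live token below its bound. So each removal of a token after its first can be charged to a different occurrence of it in the input of a partial call. There are at most $4\nu+\nu/t$ removals of singles.

\item \emph{Groups of a partial call $X$.} Each removal takes the pivot out of its group, so there are at most $|S_X|$ of them. The total is at most $\nu/t$.

\item \emph{Groups removed in a round whose child $Y$ is partial.} By Lemma~\ref{lem:size}, the round removes at most $|U_Y|/t$ entries. The total is at most $(L+1)\nu/t\le2\nu$.

\item \emph{Groups of a full call $X$, removed in a round whose child is full.} Here we use the charging idea of \cite{DMSY26}. Let $Y_1,\dots,Y_f$ be the children of $X$. The open forest does not change between consecutive children or after the last one. Give color $i$ to the nodes of $U_{Y_i}$. Give color $0$ to the other nodes of $U_X$, whose final keys lie below $\mu^-_{Y_1}$. Colors are then nondecreasing in the final key, and every node of $F_X$ has a color.

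Suppose a group is removed in rounds $i_1<\dots<i_g$, and put $i_0=0$. Let $x_j$ be the node of its pivot at the $j$th removal. For $j\ge2$, this pivot was live when it was chosen, just before the call $Y_{i_{j-1}}$. By Observation~\ref{ob:mu}, the color of $x_j$ is at least $i_{j-1}$, and this is trivial for $j=1$. The key of the pivot is below the bound of $Y_{i_j}$. So if $Y_{i_j}$ is full, the color of $x_j$ is at most $i_j$.

An integer lies in at most two of the intervals $[i_{j-1},i_j]$. Hence the group has at most twice as many removals of the present kind as its segment has colors. By Lemma~\ref{lem:groups}, the call $X$ has at most $2|U_X|/k+4b_X$ such removals, where $b_X$ is the number of bichromatic edges of $F_X$.

Fix an edge of $\Gamma$. By Observation~\ref{ob:window}(a), the calls $X$ for which $U_X$ contains both its ends form a path down from the top call. The edge can be counted in $b_X$ only for the last call on this path. So $\sum_Xb_X\le2\nu$. By \eqref{eq:par}, also $\sum_X|U_X|/k\le(L+1)\nu/k\le3\nu$.\qedhere
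\end{enumerate}
\end{proof}

The hidden constants do not depend on $\inner$, $c$ or $N$. Lemmas~\ref{lem:size} and~\ref{lem:time} therefore prove Lemma~\ref{lem:main}.

\subsection{Base Case}\label{sec:base}

\begin{algorithm}[H]
\caption{\Advance$(B,S,0)$}\label{alg:base}
$\ds\gets$ a binary heap on $S$;\quad $Z\gets\emptyset$;\quad $\rho\gets0$\;
\While{$\ds$ is nonempty and $\rho<R_0$}{
  Remove the smallest token $(x,\kappa)$ from $\ds$\;
  \If{it is live}{
    \Visit$(x)$;\quad \Close$(\{x\})$\;
    \ForEach{new token $\tau$}{
      Release $\tau$;\quad $\rho\gets\rho+1$\;
      \leIf{the key of $\tau$ is below $B$}{insert $\tau$ into $\ds$}{add $\tau$ to $Z$}
    }
  }
}
\Return the live tokens in $\ds$ and $Z$, and the number $\rho$\;
\end{algorithm}

The heap always contains every live token with key below $B$. So a live token removed from it has key $\mu$, and once its node is closed, $\mu$ exceeds that key. An iteration creates at most two tokens, so $\rho\le R_0+1$. There are at most $|S|+\rho=O(t^3)$ iterations, and the time is $O(1+t(|S|+\rho))$. All claims of Lemma~\ref{lem:correct} follow for $l=0$.

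\section{Applications}\label{sec:apps}

\subsection{Hyperpaths and Games}

In a directed hypergraph, a hyperarc has a set of tails, a head and a weight $w\ge0$. The two standard cost measures~\cite{GLPN93} add $w$ to the sum or to the maximum of the costs of the tails. Both are superior functions on $[0,\infty]$.

A \emph{shortest path game} is played on a directed graph with nonnegative edge weights and a set of targets. Every other vertex has an outgoing edge and belongs to Min or to Max, who chooses the next edge there. Min pays the total weight up to the first target, or $\infty$ if no target is reached.

\begin{corollary}\label{cor:games}
In the comparison-addition model, single-source shortest hyperpaths under either measure can be computed in $O(m\lambda(n))$ time, where $m$ is the size of the hypergraph. The values and optimal positional strategies of a shortest path game with $n$ vertices and $m$ edges can be computed in $O((m+n)\lambda(n))$ time.
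\end{corollary}
\begin{proof}
For hyperpaths, use one rule per hyperarc and the constant $0$ at the source. For games, give each target the constant $0$. Give a Min vertex $v$ the rule $v\gets w_{vu}+u$ for each edge $(v,u)$, and a Max vertex $v$ the single rule $v\gets\max_u(w_{vu}+u)$.

The recorded rules define a strategy for Min that reaches a target from each $v$ of finite value, at cost at most $\val(v)$. Let Max always choose an edge that maximizes $w_{vu}+\val(u)$. Then $\val(v)\le w_{vu}+\val(u)$ along every move of either player, so every play from $v$ costs at least $\val(v)$.
\end{proof}

\subsection{Causal Schemes and the Eikonal Equation}

A \emph{causal scheme} has $n$ unknowns $x_v\in\mathbb{R}\cup\{\infty\}$. Some have prescribed finite values, and each of the others must satisfy $x_v=\Phi_v(x)$. The function $\Phi_v$ depends on $O(1)$ unknowns, called its \emph{stencil}, and is evaluated in $O(1)$ time. It is nondecreasing, and equals $\infty$ if all its arguments do. Finally, it is \emph{causal}: if $\Phi_v(x)=y<\infty$, then raising every argument that is at least $y$ to $\infty$ leaves the value unchanged.

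The main example is the upwind scheme for the eikonal equation $f\,|\nabla x|=1$ on a $p$-dimensional grid with spacing $h$ and speed $f>0$~\cite{Set96}. There $\Phi_v(x)$ is the solution $y$ of
\[
\sum_{i=1}^p\max\bigl\{0,\ y-\min\{x_{v-e_i},x_{v+e_i}\}\bigr\}^2=(h/f_v)^2,
\]
where missing neighbors count as $\infty$. As in fast marching, we assume exact arithmetic and square roots at unit cost.

\begin{corollary}\label{cor:causal}
Every causal scheme has a unique solution, which can be found in $O(n\lambda(n))$ time.
\end{corollary}
\begin{proof}
Use a constant rule for each prescribed value. For every other $v$ and every nonempty subset $I$ of its stencil, add the rule $v\gets\max\{\max_{u\in I}x_u,\ \Phi_v(x^I)\}$, where $x^I$ is $x$ with all coordinates outside $I$ raised to $\infty$. These rules are superior and have total size $O(n)$. Each is at least $\Phi_v(x)$, and if $\Phi_v(x)$ is finite, equality holds for $I=\{u:x_u<\Phi_v(x)\}$. Since $\val(v)$ is the minimum of its rules evaluated at $\val$, the vector $\val$ is a solution.

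Suppose $x\ne x'$ are solutions. Among the $v$ where they differ, choose one that minimizes $y=\min\{x_v,x'_v\}$, and assume $y=x_v$. The solutions agree on $I=\{u:x_u<y\}$. So $x'_v=\Phi_v(x')\le\Phi_v(x^I)=y$, a contradiction.
\end{proof}

Appendix~\ref{app:grid} lowers the bound to $O(n)$ on grids, which proves Theorem~\ref{thm:grid}.

\appendix
\section{Missing Proofs}

\subsection{Proof of the Reduction}\label{app:reduction}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
A new label always exceeds the label of the scanned node. A variable is touched only when its value falls. The largest label among the in-neighbors of a helper never increases, so neither does the label of the helper, and the counter $\sigma$ makes its key fall strictly. The counter also makes every key new. Thus we have a relaxation process. All counters are $O(m+q)$.

Consider a rule of arity $a\ge1$. For $a<i\le2a$, the only in-neighbor of $z_i$ is $z_{i-1}$, so $z_i$ is scanned at most as often as $z_{i-1}$. The rule is evaluated once per scan of $z_{2a}$, at cost $O(a)$. This is covered by the scans of $z_{a+1},\dots,z_{2a}$. All other work is constant per scan.

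By monotonicity and induction over the touches, each finite $d[v]$ of a variable $v$ is at least the cost of some derivation of $v$.

Now suppose nothing is pending. Let $u$ be a helper whose in-neighbors all have finite keys. The in-neighbor that received its last key latest was scanned afterwards, and this scan touched $u$. So the last touch of $u$ comes after all key assignments to its in-neighbors, and $d[u]$ is the maximum of their final values.

Apply this along the helper paths of a rule $v\gets g(u_1,\dots,u_a)$ whose arguments have finite values. The last scan of $z_{2a}$ sees the final values of the arguments, and has $x=\max_id[u_i]$. Since $g$ is superior, we conclude that
\begin{equation}\label{eq:closed}
d[v]\le g(d[u_1],\dots,d[u_a]).
\end{equation}
This inequality is trivial for constants and for rules with an infinite argument. By induction over derivations, $d[v]$ is at most the cost of every derivation of $v$. Hence $d[v]=\val(v)$.

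Finally, consider the rule last recorded at $v$. When it was recorded, $d[v]$ was at least $g$ of the argument values at that time. These can only have fallen since, so \eqref{eq:closed} is an equality for this rule. Each argument had value at most $d[v]$ at that time. So it either has a final value below $d[v]$, or received its last key before $v$ did. The recorded rules are therefore acyclic, and they unfold into optimal derivations.
\end{proof}

\subsection{Linear Time on Grids}\label{app:grid}

We prove Theorem~\ref{thm:grid} for every causal scheme on a cubic grid of fixed dimension $p$ whose stencils consist of \emph{neighbors}, meaning points at $\ell_\infty$-distance one. The scheduler and the plan of its analysis are adapted from the planar shortest path algorithm of \cite{HKRS97}. What we add is that they apply to any relaxation process on the grid. In this section out-degrees may be as large as $3^p-1$.

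\paragraph{The process.} Keys are pairs $(d[v],-\sigma)$, with $\sigma$ as in Section~\ref{sec:reduction}. The prescribed points are initially pending with their given values. A scan of $v$ computes $y=\Phi_u(d)$ for each unprescribed neighbor $u$, and touches $u$ with value $y$ if $d[v]<y<d[u]$. Condition~\eqref{eq:touch} holds. By monotonicity, $d$ never falls below the solution $x$.

Suppose nothing is pending and $y=\Phi_u(d)$ is finite. Let $I$ be the nonempty set of stencil points with $d$-value below $y$, and let $v\in I$ be the one that received its last key latest. At the last scan of $v$, the values on $I$ were final and the other stencil values were at least $y$. By causality and monotonicity, that scan computed $y$. Hence $d[u]\le\Phi_u(d)$. Induction in increasing order of $x_u$, using causality again, now gives $d=x$.

\paragraph{The scheduler.} Pad the side length to a power of $4$ with points that are never pending, and let $n$ denote the padded size. The \emph{cubes} of level $i$ are the aligned cubes of side $4^i$. Let $\min(Q)$ be the smallest pending key in $Q$, or $\infty$ if there is none. A \emph{run} of a cube is defined recursively. On level $0$ it scans the point. On a higher level it does the following twice: if $Q$ has a pending point, run the child cube with the smallest minimum. We run the whole grid repeatedly until nothing is pending. Each such run first scans the globally smallest pending point, which is never touched again, so the algorithm terminates.

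We store $\min(Q)$ for every cube. When a scan of $v$ touches $u$, we update the cubes that contain $u$ but not $v$. A running cube recomputes its minimum from its $4^p$ children after each child run. Call a point \emph{$i$-border} if it has a neighbor outside its cube of level $i$. At most a fraction $2p/4^i$ of each such cube is $i$-border. The total cost is $O(n)$, plus $O(1)$ per run, plus $O(1)$ for each pair consisting of a level $j$ and a scan of a $j$-border point.

\paragraph{Spoiled runs.} Let $s(J)$ and $e(J)$ be the values of $\min(Q)$ at the start and end of a run $J$ of $Q$. Call $J$ \emph{spoiled} if a later scan outside $Q$ gives a point of $Q$ a key below $e(J)$. A run is \emph{clean} if neither it nor any enclosing run is spoiled. A spoiled run is \emph{outermost} if no enclosing run is spoiled. Runs of the whole grid are never spoiled.

\begin{lemma}\label{lem:spoiled}
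A cube $Q$ of level $i$ has at most as many outermost spoiled runs as it has $i$-border points.
\end{lemma}
\begin{proof}
Let $J$ be such a run, and let $J^*$ be the enclosing run of the parent cube $Q^*$. When $J$ starts, $\min(Q^*)=s(J)$. A scan inside $Q^*$ assigns only keys above $\min(Q^*)$, so $e(J^*)\ge s(J)$. Since $J^*$ is not spoiled, later scans outside $Q^*$ assign no key below $e(J^*)$ in $Q^*$. Keys do not repeat, so every key assigned in $Q^*$ after the start of $J$ exceeds $s(J)$.

Let $\kappa(J)$ be the smallest key assigned in $Q$ from outside after $J$. Then $s(J)<\kappa(J)<e(J)$. After $J$, no pending key in $Q$ is ever below $\kappa(J)$. So $\kappa(J)$ is the final key of an $i$-border point of $Q$. A later outermost spoiled run $J'$ of $Q$ has $\kappa(J')>s(J')\ge\kappa(J)$. Different runs thus correspond to different points.
\end{proof}

\paragraph{Counting runs.} A run on level $i$ contains at most $2^{i-j}$ runs on level $j$. By Lemma~\ref{lem:spoiled}, the number of unclean runs on level $j$ is at most $\sum_{i\ge j}2pn\,4^{-i}2^{i-j}=O(n/4^j)$. A clean run with $e(J)=\infty$ is the last run of its cube. Hence each point has at most one clean scan, and on positive levels every clean run other than the last run of its cube has two child runs. If $a_j$ is the number of runs on level $j$, then $a_0=O(n)$ and $a_j\le a_{j-1}/2+O(n/4^j)$. Therefore $\sum_ja_j=O(n)$.

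\paragraph{Counting border scans.} Fix $j$. The $j$-border points have $O(n/4^j)$ clean scans. Outermost spoiled runs on levels $i\ge j$ contain $\sum_{i\ge j}O(n4^{-i})\,2^i=O(n/2^j)$ scans in all.

For $i<j$, the cubes of level $i$ that contain a $j$-border point cover $O(n4^{i-j})$ points. By Lemma~\ref{lem:spoiled}, they have $O(n/4^j)$ outermost spoiled runs, each containing at most $2^i$ scans. Summing over $i<j$ again gives $O(n/2^j)$.

Summing over $j$ gives $O(n)$, which completes the proof of Theorem~\ref{thm:grid}.\qed

\end{document}
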